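\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Xset}{\mathsf{X}}
\newcommand{\define}{\triangleq}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fr}{\mathrm{F}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{On the classical cost of the quantum singular value transformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast a classical computer can imitate the quantum singular value transformation of a matrix stored in a sampling data structure. Let $A$ be Hermitian with $\|A\|\le1$ and $\|A\|_\Fr\le\Phi$, and let $p$ be a bounded polynomial of degree $d$. Using a particle filter with variance-minimising first-stage weights, we compute a sparse description of $p(A)b$ with error $\eps$ in $\tO(d^4\Phi^4\eps^{-2})$ operations. The earlier bound had $d^{11}$ in place of $d^4$, and we show that the new one is optimal in all three parameters up to logarithms. We also prove that, for every $\nu>0$, estimating a single entry of $p(A)$ to a suitable constant accuracy takes of the order of $(d\Phi)^{4-\nu}$ classical queries at least. The earlier lower bounds were quadratic in $\Phi$. Since the quantum cost is $\tO(d\Phi)$, the exponent of the quantum speed-up for this problem is exactly four.
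\end{abstract}

\section{Introduction}

Many quantum algorithms for data analysis apply a polynomial $p$ to a large matrix $A$ and let the result act on a vector $b$. Regression, recommendation systems and Hamiltonian simulation are of this kind. They are unified by the \emph{quantum singular value transformation} (QSVT) of \citet{gslw}. Suppose that $A$ is stored in the data structure of \citet{kp}, that its operator norm is at most $1/2$ and its Frobenius norm at most $\Phi$, and that $p$ has degree $d$ and is bounded by one on $[-1,1]$. An entry of $p(A)b$ can then be estimated within $\eps\|b\|$ at the quantum cost $\tO(d\Phi/\eps)$ \citep[see also][]{cgj}. Here and below $\tO$ hides logarithmic factors.

\citet{tang} discovered that the same data structure supports classical algorithms whose cost is also independent of the dimension, so that the speed-up is only polynomial. The degree of this polynomial matters, as quadratic speed-ups are not expected to survive the overhead of error correction whereas quartic ones may \citep{babbush}. This degree has remained undetermined. \citet{chia} simulate the QSVT in $\tO(d^{22}\Phi^6\eps^{-6})$ operations, and \citet{bt} reduced the cost to $\tO(d^{11}\Phi^4\eps^{-2})$. In the other direction, \citet{ms} used communication complexity to prove lower bounds of order $\Phi^2$ for several problems in this class. These are the best general bounds known to us, and they place the exponent of the speed-up between $2$ and $11$.

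In this article we show that the exponent is $4$. We first solve the problem of \citet{bt} in $\tO(d^4\Phi^4\eps^{-2})$ operations (Theorem~\ref{th:upper}) and prove a matching lower bound (Theorem~\ref{th:description}). That lower bound concerns algorithms which describe the whole vector, something the quantum algorithm does not do. We therefore also prove that even one entry of $p(A)$ requires $(d\Phi)^{4-\nu}$ adaptive classical queries (Theorem~\ref{th:entry}). Together these results identify the speed-up.

The algorithm rests on an idea from the analysis by \citet{dmo} of the \emph{auxiliary particle filter} of \citet{ps}. In that filter the ancestors of new particles are selected using freely chosen \emph{first-stage weights}, and the choice is compensated afterwards. \citet{dmo} split the variance into a propagated part and a part created in the current iteration, and minimise the latter by the Cauchy--Schwarz inequality. We do the same for signed particles representing a vector. The optimal first-stage weight turns out to be a column norm, which the data structure provides. Moreover, the minimal variance is the square of a norm of the particle system, and this norm is controlled by the same recursion as the error.

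Several ingredients have precedents. Sampling in proportion to norms is classical in approximate matrix multiplication \citep{dkm}, and \citet{lw} treat iterations in linear algebra as signed particle systems. Subsampling the inner products of a sampled iteration appears in \citet{sm} and \citet{bt}, and the latter also use Chebyshev recurrences. Unlike \citet{bt}, we do not sketch $A$ in advance, and we treat the centre and the edges of the spectrum by different recursions.

For the lower bound we pass a hidden sign along a long chain of noisy rank-one matrices. The use of a long chain is borrowed from $k$-fold Forrelation \citep{aa,bs}, and \citet{cgw} used a single such matrix to bound the classical cost of finding an eigenvector. Our analysis proceeds by proving decay of correlations in the posterior distribution, by means of the covariance formula of \citet{hs}. Some consequences of the results are given in Section~\ref{sec:applications}, and all proofs are collected in the appendix.

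\section{Notation and basic concepts}

\subsection{Model description}

Vectors and matrices are indexed by a finite set $\Xset$, and $e_j$ is the $j$th coordinate vector. We write $\|\cdot\|$ for the Euclidean and operator norms and $\|\cdot\|_\Fr$ for the Frobenius norm. The Chebyshev polynomials of the first and second kinds are $T_k$ and $U_k$. We work under the following assumptions.

\begin{itemize}
\item[\bf(A1)] \emph{The matrix $A\neq0$ is Hermitian, $\|A\|\le1$, $\|A\|_\Fr\le\Phi$ with $\Phi\ge1$, and $\|b\|=1$.}
\item[\bf(A2)] \emph{The polynomial $p$ is real, has degree at most $d$ with $d\geq1$, and satisfies $|p|\le1$ on $[-1,1]$.}
\end{itemize}

Rectangular matrices are covered as well. If $p$ is even or odd, the singular value transformation of a matrix $C$ is a block of $p(A)$ for $A=\left(\begin{smallmatrix}0&C\\C^*&0\end{smallmatrix}\right)$.

Put $a(j)\define\|Ae_j\|$ and $\rho(j)\define a(j)^2/\|A\|_\Fr^2$. The input is accessed through the usual \emph{sampling and query oracle}. One call does one of the following:
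\begin{itemize}
\item returns one of the numbers $A(i,j)$, $a(j)$, $\|A\|_\Fr$ or $b(i)$;
\item draws an index from $\rho$ or from the distribution $|b(\cdot)|^2$;
\item draws, for a given $j$, an index from the distribution $|A(\cdot,j)|^2/a(j)^2$.
\end{itemize}
Such an oracle can be set up in time linear in the number of non-zero entries. Oracle calls, arithmetic operations and uniform random numbers have unit cost. In the lower bounds only oracle calls are counted.

A \emph{weighted sample} is a finite list $z=\{(\xi_s,\omega_s)\}_s$ with $\xi_s\in\Xset$, $a(\xi_s)>0$ and $\omega_s\in\mathbb{C}$. We identify it with the vector $\sum_s\omega_se_{\xi_s}$ and define its \emph{mass} by
\[
|z|\define\sum_s|\omega_s|\,a(\xi_s).
\]
A pair $(\beta,z)$ with $\beta\in\mathbb{C}$ is called a \emph{description} of the vector $\beta b+Az$. The problem of \citet{bt} is to compute a description of a vector close to $p(A)b$.

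\subsection{A particle filter for matrix products}

Given a description of $u$, we need a description of a vector close to $Au$. It suffices to find a sparse unbiased estimate $\tilde z$ of $u$ and return $(0,\tilde z)$. Algorithm~\ref{alg:step} draws the new particles from $\rho$ and estimates $u$ at each of them from $L$ ancestors. These are selected with the help of a positive first-stage weight function $t$. As in the marginal particle filter \citep{klaas}, each new weight is an average over several ancestors.

\begin{algorithm}[h]
\caption{One multiplication}\label{alg:step}
\begin{algorithmic}[1]
\Require A description $(\beta,z)$ of $u$, where $z=\{(\xi_s,\omega_s)\}_s$, and integers $N,L\geq1$.
\State Let $\tau_s\define|\omega_s|t(\xi_s)/\sum_{s'}|\omega_{s'}|t(\xi_{s'})$.
\For{$i=1,\dots,N$, independently,}
\State draw $\tilde\xi_i\sim\rho$ and, independently, indices $I_1,\dots,I_L$ from $(\tau_s)_s$;
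\State set $\displaystyle\tilde\omega_i\define\frac1{N\rho(\tilde\xi_i)}\Big[\beta b(\tilde\xi_i)+\frac1L\sum_{l=1}^L\frac{\omega_{I_l}}{\tau_{I_l}}A(\tilde\xi_i,\xi_{I_l})\Big]$.
\EndFor
\State Return $\tilde z\define\{(\tilde\xi_i,\tilde\omega_i)\}_{i=1}^N$.
\end{algorithmic}
\end{algorithm}

If $|z|=0$, no ancestors are drawn and the sum over $l$ is omitted.

\section{Bounds for the produced approximations}

\subsection{First-stage weights and propagation of the error}

We begin with the error created by one multiplication.

\begin{lemma}\label{lem:step}
Assume {\bf(A1)} and put
\[
v(t)\define\|u\|^2+\frac1L\Big(\sum_s|\omega_s|t(\xi_s)\Big)\Big(\sum_s|\omega_s|\frac{a(\xi_s)^2}{t(\xi_s)}\Big).
\]
The output of Algorithm~\ref{alg:step} satisfies
\[
\E A\tilde z=Au,\qquad \E\|A\tilde z-Au\|^2\le\frac{\Phi^2v(t)}N,\qquad \E|\tilde z|^2\le\Phi^2v(t).
\]
The function $v$ is minimised by $t=a$, and $v(a)=\|u\|^2+|z|^2/L$.
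\end{lemma}

This is the rule of \citet{dmo}, according to which the optimal first-stage weight is the root mean square of the incremental weight times the target function. Here the incremental weight is $A(i,j)/\rho(i)$ and the target is $i\mapsto Ae_i$, so the root mean square is $\|A\|_\Fr\,a(j)$. From now on $t=a$.

Consider next a \emph{linear recursion}
\begin{equation}\label{eq:recursion}
u_k=\beta_kb+\sum_{j<k}c_{kj}v_j\quad(1\le k\le K+1),\qquad v_k=Au_k\quad(1\le k\le K).
\end{equation}
We call $u_1,\dots,u_K$ its \emph{inputs} and $u_{K+1}$ its \emph{result}. If an error $\zeta_j$ is added to each product $v_j$, then $u_k$ changes by $\sum_{j<k}G_{kj}(A)\zeta_j$. The \emph{response polynomials} are given by
\[
G_{kj}(x)\define c_{kj}+x\sum_{j<i<k}c_{ki}G_{ij}(x).
\]
In particular, $c_{kj}=G_{kj}(0)$.

\begin{itemize}
\item[\bf(A3)] \emph{For constants $\Gamma,W,W'\ge1$:}
\begin{itemize}
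\item[\it i)] \emph{$\|u_k\|\le1$ and $\sum_j|c_{kj}|\le W$ for $k\le K$, and $\sum_j|c_{K+1,j}|\le W'$;}
\item[\it ii)] \emph{$\sum_j\|G_{kj}(A)\|^2\le\Gamma$ for $k\le K+1$.}
\end{itemize}
\end{itemize}

The particle version of \eqref{eq:recursion} is as follows. Let $z_k$ be the concatenation of the samples $\tilde z_j$, $j<k$, with the weights of $\tilde z_j$ multiplied by $c_{kj}$. Obtain $\tilde z_k$ by applying Algorithm~\ref{alg:step} to $(\beta_k,z_k)$, and write $\hat u_k\define\beta_kb+Az_k$.

\begin{theorem}\label{th:recursion}
Assume {\bf(A1)} and {\bf(A3)}, and let $N\ge4\Gamma\Phi^2$ and $L\ge4W^2\Phi^2$. Then
\[
\E\|\hat u_{K+1}-u_{K+1}\|^2\le\frac{2\Gamma\Phi^2}N,\qquad \E|z_{K+1}|^2\le2(W'\Phi)^2 .
\]
The computation takes $O(KNL+K^2)$ operations.
\end{theorem}

Thus a root mean square error $\eps$ costs $O(K\Gamma W^2\Phi^4\eps^{-2}+K^2)$. The number $L$ of ancestors does not depend on $\eps$.

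\subsection{Bounded polynomials}

It remains to find recursions for which $K\Gamma W^2$ is small. The plain Chebyshev recursion gives $\tO(d^6)$. Errors are amplified near the eigenvalues $\pm1$, so that $\Gamma=\tO(d^3)$, and mass accumulates near the eigenvalue $0$, so that $W=O(d)$. Since the two effects occur in different parts of the spectrum, they can be separated. We write $p$, up to a small error, as a sum of two polynomials. Up to logarithms, the first is computed with $(K,\Gamma,W)=(d,d^3,1)$ and the second with $(K,\Gamma,W)=(d,d,d)$.

\begin{theorem}\label{th:upper}
Assume {\bf(A1)} and {\bf(A2)}, let $\eps\in(0,1)$ and put $\Lambda\define\log(2d/\eps)$. In
\[
O(d^4\Phi^4\eps^{-2}\Lambda^6)
\]
operations one can compute a description $(\beta,z)$ of a vector $y$ such that $\E\|y-p(A)b\|^2\le\eps^2$. The sample $z$ has $O(d^2\Phi^2\eps^{-2}\Lambda^4)$ particles, and $\E(|\beta|+|z|)^2=O(d^2\Phi^2\Lambda^4)$.
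\end{theorem}

The description gives the kind of access to $y$ that a quantum state would give.

\begin{corollary}\label{cor:access}
An entry of $y$ can be computed in $O(d^2\Phi^2\eps^{-2}\Lambda^4)$ operations. Given $(\beta,z)$ with $y\neq0$, an index can be drawn from $|y(\cdot)|^2/\|y\|^2$ at an expected cost $\mathcal{T}/\|y\|^2$, where $\E \mathcal{T}=O(d^4\Phi^4\eps^{-2}\Lambda^8)$.
\end{corollary}

\section{Identifying the optimal cost}

The next two results apply to all randomised adaptive algorithms using the oracle. The first shows that only the logarithms in Theorem~\ref{th:upper} can be improved.

\begin{theorem}\label{th:description}
There are absolute constants $c,\eps_0>0$ such that the following holds for $d\ge2$, $\Phi\ge1$ and $0<\eps\le\eps_0$. Suppose that, under {\bf(A1)} and {\bf(A2)}, an algorithm returns with probability at least $2/3$ a description of a vector within distance $\eps$ of $p(A)b$. Then it makes at least $c\,d^4\Phi^4\eps^{-2}$ oracle calls on some input.
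\end{theorem}

The second concerns a task that the quantum algorithm performs, and places no restriction on how the answer is represented.

\begin{theorem}\label{th:entry}
For every $\nu\in(0,1)$ there are positive constants $\eps_\nu$, $c_\nu$ and $d_\nu$ such that, for all $d\ge d_\nu$ and $\Phi\ge1$, there is a polynomial $p$ satisfying {\bf(A2)} with the following property. Suppose that an algorithm estimates a prescribed entry of $p(A)$ within $\eps_\nu$, with probability at least $2/3$, whenever $A$ is real symmetric, $\|A\|\le1/2$ and $\|A\|_\Fr\le\Phi$. Then it makes at least $c_\nu(d\Phi)^{4-\nu}$ oracle calls on some input.
\end{theorem}

Theorem~\ref{th:upper} with $b=e_j$ estimates any entry of $p(A)$. Hence, for each $\nu$ and each sufficiently small fixed accuracy, the classical cost of this task lies between constant multiples of $(d\Phi)^{4-\nu}$ and $(d\Phi)^4\log^6d$ for all large $d$. The quantum cost is $\tO(d\Phi)$. This is the sense in which the speed-up is exactly quartic.

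The hard matrices consist of a chain of dense $n\times n$ blocks, with $n$ of order $(d\Phi)^2$. Each entry is a random sign with a bias of order $n^{-1/2}$, and the product of the blocks transmits one hidden bit. An algorithm making $n^{2-\kappa}$ queries can read a small fraction of the rows completely, and each such row couples two layers strongly. However, the rows read in different layers are nearly orthogonal. Information about the bit is therefore reduced by a power of $n$ every four layers.

The lower bounds are statements about the oracle, and do not apply to algorithms that preprocess $A$ in other ways. Also, $\eps_\nu$ decreases with $\nu$, and we do not determine the optimal dependence on $\eps$ for a single entry.

\section{Applications}\label{sec:applications}

We give three instances of Theorem~\ref{th:upper}. The required bounded polynomial approximations can be found in \citet{gslw}.

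\subsection{Hamiltonian simulation}
For $T\ge1$, the functions $\cos(Tx)$ and $\sin(Tx)$ are approximated within $\eps$ on $[-1,1]$ by polynomials of degree $O(T+\log(1/\eps))$. A description of $e^{-iTA}b$ with error $\eps$ therefore costs $\tO(T^4\Phi^4\eps^{-2})$.

\subsection{Regression}
Suppose that the non-zero singular values of $A$ lie in $[\sigma,1]$. On this range $\sigma/(2x)$ is approximated within $\eps$ by a bounded odd polynomial of degree $O(\sigma^{-1}\log(1/\eps))$. We obtain the least squares solution $A^+b$ with error $\eps/\sigma$ at the cost $\tO(\sigma^{-4}\Phi^4\eps^{-2})$. The system need not be consistent.

\subsection{Recommendation systems}
The algorithm of \citet{kp} keeps the components of a vector along large singular values and removes those along small ones. For thresholds $\sigma$ and $\sigma/2$ this is done by a bounded even polynomial of degree $O(\sigma^{-1}\log(1/\eps))$, and the cost is again $\tO(\sigma^{-4}\Phi^4\eps^{-2})$.

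In all three cases the bound of \citet{bt} has the exponent $11$ on $T$ or $1/\sigma$.

\appendix
\section{Proofs}

\subsection{Proof of Lemma~\ref{lem:step}}

Let $\check u(j)$ be the expression in square brackets in Algorithm~\ref{alg:step}, with $\tilde\xi_i$ replaced by a fixed $j$. Its mean is $u(j)$ and its variance is at most $L^{-1}\sum_s|\omega_s|^2|A(j,\xi_s)|^2/\tau_s$. Summing over $j$ gives
\[
\sum_j\E|\check u(j)|^2\le\|u\|^2+\frac1L\sum_s\frac{|\omega_s|^2a(\xi_s)^2}{\tau_s}=v(t).
\]
The vectors $N\tilde\omega_iAe_{\tilde\xi_i}$ are independent and identically distributed. Their mean is $Au$, because $Ae_j=0$ when $\rho(j)=0$. Their second moment is
\[
\sum_{j:\rho(j)>0}\frac{a(j)^2}{\rho(j)}\E|\check u(j)|^2\le\Phi^2v(t).
\]
Now $A\tilde z$ is the average of these vectors and $|\tilde z|$ is the average of their norms, which gives the three claims. By the Cauchy--Schwarz inequality, the product of the two sums in $v(t)$ is at least $|z|^2$, with equality for $t=a$. \qed

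\subsection{Proof of Theorem~\ref{th:recursion}}

By Lemma~\ref{lem:step}, the errors $\zeta_j\define A\tilde z_j-A\hat u_j$ are martingale differences. With $s_j\define\E[\|\hat u_j\|^2+|z_j|^2/L]$, the lemma also gives $\E\|\zeta_j\|^2\le\Phi^2s_j/N$ and $\E|\tilde z_j|^2\le\Phi^2s_j$. We have
\[
\hat u_k-u_k=\sum_{j<k}G_{kj}(A)\zeta_j,\qquad |z_k|=\sum_{j<k}|c_{kj}|\,|\tilde z_j|.
\]
Orthogonality of the martingale differences and Minkowski's inequality yield
\begin{equation}\label{eq:two}
\E\|\hat u_k-u_k\|^2\le\frac{\Gamma\Phi^2}N\max_{j<k}s_j,\qquad
\E|z_k|^2\le\Big(\sum_j|c_{kj}|\Big)^2\Phi^2\max_{j<k}s_j .
\end{equation}
Since $\E\hat u_k=u_k$, it follows that $s_k\le1+(\frac14+\frac14)\max_{j<k}s_j$ for $k\le K$. Hence $s_k\le2$ by induction, and \eqref{eq:two} for $k=K+1$ proves both bounds.

To draw an ancestor from $z_k$, first draw $j$ with probability proportional to $|c_{kj}||\tilde z_j|$ and then draw a particle of $\tilde z_j$. Alias tables for the two stages cost $O(K+N)$ per step, after which each draw takes constant time. \qed

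\subsection{Proof of Theorem~\ref{th:upper}}

The following estimate is close to the stability bounds of \citet{bt} for the Clenshaw recurrence. We need a version with damping.

\begin{lemma}\label{lem:tails}
Let $P=\sum_{k=0}^DP_kT_k$ be real, with $|P|\le1$ on $[-1,1]$. For $h\in[0,1]$, $x\in[-1,1]$ and $0\le j<D$, we have $|\sum_kP_kh^kT_k(x)|\le1$ and
\[
\Big|\sum_{k>j}P_kh^{k-j-1}U_{k-j-1}(x)\Big|\le2(1+\log D)\min\Big\{\frac1{\sqrt{1-x^2}},\frac{\pi D}2\Big\}.
\]
\end{lemma}

\begin{proof}
Write $x=\cos\varphi$ with $\varphi\in[0,\pi]$. The first sum is a harmonic function of $he^{i\varphi}$ with boundary values $P(\cos\varphi)$, so the maximum principle applies.

For the second, let $f(\zeta)\define\sum_{k>j}P_k\zeta^{k-j-1}$. On the unit circle, $\zeta^{j+1}f(\zeta)$ is the convolution of $2P(\cos\cdot)$ with $\sum_{k=j+1}^De^{ik\varphi}$. The normalised $L^1$ norm of this kernel is at most $\pi^{-1}\int_0^\pi\min(D,\pi/\varphi)\,d\varphi=1+\log D$. Thus $|f|\le2(1+\log D)$ on the closed disc.

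The sum to be bounded equals $g(\varphi)/\sin\varphi$, where $g(\varphi)\define\operatorname{Im}[e^{i\varphi}f(he^{i\varphi})]$. This gives the first term of the minimum. The trigonometric polynomial $g$ has degree at most $D$ and vanishes at $0$ and $\pi$. Bernstein's inequality and $\min(\varphi,\pi-\varphi)\le\frac\pi2\sin\varphi$ give the second term.
\end{proof}

The theorem is proved in four steps.

\textbf{(I) Splitting the polynomial.} Write $p=\sum_{k=0}^dp_kT_k$, so that $|p_k|\le2$. Let $\ell=O(\Lambda)$ be the least integer such that $2d^2(3/4)^\ell\le\eps/4$, and put
\[
h(x)\define1-(1-x^2)^\ell,\qquad \tilde p(x)\define\sum_{k=0}^dp_kh(x)^kT_k(x).
\]
The degree of $\tilde p$ is at most $d_1\define d(2\ell+1)$. By Lemma~\ref{lem:tails}, $|p-\tilde p|\le2$ on $[-1,1]$. Hence $|p-\tilde p|\le2T_{d_1}(2)\le2\cdot4^{d_1}$ on $[-2,2]$, by the extremal property of Chebyshev polynomials. For $1/2\le|x|\le1$ we have $1-h^k\le k(3/4)^\ell$, so that $|p-\tilde p|\le\eps/4$ there.

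Let $w(x)$ be the probability that a binomial variable with parameters $256d_1$ and $x^2/4$ is at most $32d_1$. This is a polynomial of degree at most $512d_1$ with values in $[0,1]$ on $[-2,2]$. Hoeffding's inequality gives $1-w\le e^{-2d_1}\le\eps/8$ for $|x|\le1/2$, and $w\le4^{-d_1}$ for $1\le|x|\le2$. Therefore $q\define(p-\tilde p)w$ has degree at most $D\define513d_1=O(d\Lambda)$, and
\begin{equation}\label{eq:split}
|q|\le2\ \text{ on }[-2,2],\qquad|p-\tilde p-q|\le\eps/4\ \text{ on }[-1,1].
\end{equation}
The coefficients of these polynomials, and of the two recursions below, can be computed in $O(D^3)$ operations.

\textbf{(II) The centre of the spectrum.} Write $q(x)=\sum_{k=0}^Dq_kT_k(x/2)$. Use the recursion
\[
x_0=b,\qquad x_1=\tfrac12Ax_0,\qquad x_{k+1}=Ax_k-x_{k-1},
\]
with result $\sum_kq_kx_k=q(A)b$. The inputs $x_k=T_k(A/2)b$ have norm at most one.

An error $\zeta$ in $Ax_j$ changes $x_k$, $k>j$, by $U_{k-j-1}(A/2)\zeta$, or by half of this if $j=0$. We have $|U_k|\le2/\sqrt3$ on $[-1/2,1/2]$. By Lemma~\ref{lem:tails} applied to $q(2\,\cdot)/2$ with $h=1$, the response polynomials of the result are $O(\log D)$ on $[-1,1]$. Recalling that $c_{kj}=G_{kj}(0)$, we obtain {\bf(A3)} with
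\[
K=O(d\Lambda),\qquad\Gamma=O(d\Lambda^3),\qquad W=O(d\Lambda),\qquad W'=O(d\Lambda^2).
\]

\textbf{(III) The edges of the spectrum.} To apply $h(A)$ to a vector $g$, set $g_0=g$ and $g_{i+1}=g_i-A(Ag_i)$ for $0\le i<\ell$. Return $g-g_\ell$, represented as the sum of the $\ell$ products $A(Ag_i)$. This representation does not contain the representation of $g$, which is what prevents the mass from accumulating. Since $\|A\|\le1$ and $\|I-A^2\|\le1$, an error $\zeta$ in $g$ or in one of the $2\ell$ products changes each later input of this subroutine, and its output, by at most $\|\zeta\|$.

Now put $x_0=b$, $x_0'=Ab$ and, in round $k=0,\dots,d-1$,
\[
y_k=2Ax_k-x_k',\qquad x_{k+1}=h(A)y_k,\qquad x_{k+1}'=h(A)x_k.
\]
Omit the argument $A$ and set $T_{-1}=T_1$. Induction gives $x_k=h^kT_kb$, $x_k'=h^kT_{k-1}b$ and $y_k=h^kT_{k+1}b$. So all inputs have norm at most one, and the result $\sum_kp_kx_k$ equals $\tilde p(A)b$. There are $K=d(4\ell+1)+1$ products. For $k\geq1$, each of $x_k$ and $x_k'$ is a sum of $\ell$ of them. Thus we may take $W=2\ell+2$ and $W'=2d\ell$.

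A perturbation $(\zeta,\zeta')$ of $(x_k,x'_k)$ changes $x_{k+j}$, $x'_{k+j}$ and $y_{k+j}$ by
\[
h^j(U_j\zeta-U_{j-1}\zeta'),\qquad h^j(U_{j-1}\zeta-U_{j-2}\zeta'),\qquad h^j(U_{j+1}\zeta-U_j\zeta'),
\]
respectively, where $U_{-1}=0$ and $U_{-2}=-1$. An error of norm one in a product of round $k-1$ changes the inputs of that round, and each of $x_k$ and $x'_k$, by at most $2$. An error in the initial product affects $x'_0$ only. Since $|U_j|\le j+1$, all responses of inputs have norm $O(d)$.

The change in the result is
\[
\sum_{j\ge0}p_{k+j}h^jU_j\zeta-h\sum_{j\ge1}p_{k+j}h^{j-1}U_{j-1}\zeta',
\]
with $\zeta=0$ if $k=0$. By Lemma~\ref{lem:tails}, applied at each eigenvalue, both operators have norm $O(d\Lambda)$. Thus {\bf(A3)} holds with
\[
K=O(d\Lambda),\qquad\Gamma=O(d^3\Lambda^3),\qquad W=O(\Lambda),\qquad W'=O(d\Lambda).
\]

\textbf{(IV) Conclusion.} In both recursions $K\Gamma W^2=O(d^4\Lambda^6)$. By Theorem~\ref{th:recursion}, each can be run with root mean square error $\eps/4$ within the stated cost. Adding the two descriptions gives a pair $(\beta,z')$ with $\beta=\tilde p(0)+q(0)$, so that $|\beta|\le3$, and with $\E|z'|^2=O(d^2\Phi^2\Lambda^4)$.

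Finally we thin $z'=\{(\xi_s,\omega_s)\}_s$. Draw $M$ particles independently with probabilities $\tau_s=|\omega_s|a(\xi_s)/|z'|$, and give them the weights $\omega_s/(M\tau_s)$. The resulting sample $z$ satisfies $|z|=|z'|$ and $\E\|Az-Az'\|^2\le\E|z'|^2/M$. This is at most $\eps^2/16$ for some $M=O(d^2\Phi^2\eps^{-2}\Lambda^4)$. Together with \eqref{eq:split}, the four errors add up to at most $\eps$. \qed

\subsection{Proof of Corollary~\ref{cor:access}}

The first claim is immediate. For the second we use rejection sampling, as in \citet{tang}. Put $\mu\define|\beta|+|z|$ and
\[
\varpi(i)\define\frac1\mu\Big(|\beta||b(i)|^2+\sum_s|\omega_s|\frac{|A(i,\xi_s)|^2}{a(\xi_s)}\Big).
\]
This is a mixture of distributions from which the oracle can draw, and $|y(i)|^2\le\mu^2\varpi(i)$ by the Cauchy--Schwarz inequality. Draw $i\sim\varpi$ and accept it with probability $|y(i)|^2/(\mu^2\varpi(i))$. The expected number of trials is $\mu^2/\|y\|^2$, and the cost of a trial is proportional to the number of particles. \qed

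\subsection{Proof of Theorem~\ref{th:description}}

Two observations are used in both lower bounds. First, the non-zero entries of our matrices have a fixed modulus and fixed positions. Only queries to these entries carry information, since all other oracle calls can be simulated.

Second, for odd $m$ the function $S_m(x)\define\sin(m\arcsin x)$ is a polynomial of degree $m$, bounded by one on $[-1,1]$. For $|mx|\le1$ it satisfies $|S_m(x)|\le|mx|$ and $|S_m(x)-mx|\le2|mx|^3$. Hence, for integers $r\ge1$,
\begin{equation}\label{eq:taylor}
|S_m(x)^r-(mx)^r|\le2r|mx|^{r+2},\qquad|mx|\le1 .
\end{equation}

Let $m$ be the largest odd integer not exceeding $d/2$, and set
\[
p\define S_m^2,\quad\lambda\define10^{-2},\quad\gamma\define\lambda/m,\quad n\define\lfloor\Phi^2/(2\gamma^2)\rfloor,\quad\omega\define10^6\eps .
\]
Take $\eps_0\define10^{-7}$, so that $\omega\le1/10$. Let $w\in\R^n$ have independent coordinates, uniform on $\{\pm\omega/\sqrt n\}$. Given $w$, let $B$ be an $\bar n\times n$ matrix whose entries are independent and equal to $\pm\bar n^{-1/2}$, with mean $w_j\bar n^{-1/2}$ in column $j$. Put
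\[
A\define\gamma\begin{pmatrix}0&B\\B^\top&0\end{pmatrix},\qquad b\define(b_1,0),\qquad b_1\define\bar n^{-1/2}(1,\dots,1).
\]
Then $\|A\|_\Fr\le\Phi$. As $\bar n\to\infty$, we have $B^\top b_1\to w$ and $B^\top B\to I+ww^\top-\operatorname{diag}(w_j^2)$ in probability. Choose $\bar n$ so large that, with probability at least $0.995$, all singular values of $(b_1\ B)$ lie in $[1/2,2]$ and $\|B^\top b_1-w\|\le\omega/100$.

On this event $\|A\|\le2\gamma$, and \eqref{eq:taylor} gives
\[
\|p(A)b-\lambda^2(BB^\top b_1,0)\|\le4(2\lambda)^3m\|Ab\|\le64\lambda^4\omega .
\]
If the algorithm succeeds with output $(\beta,z)$, where $z=(z_1,z_2)$ as a vector, then
\[
\|\beta b_1+B(\gamma z_2-\lambda^2B^\top b_1)\|\le\eps+64\lambda^4\omega .
\]
The bound on the singular values now gives $\|\gamma z_2/\lambda^2-w\|\le\omega/10$. So the signs of $z_2$ and $w$ differ in at most $n/100$ places. Taking failures into account, the expected fraction of wrong signs is at most $0.35$.

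We finish by Assouad's argument. Suppose that at most $Q$ queries are made. By the chain rule, changing the sign of $w_j$ changes the law of the transcript by a Kullback--Leibler divergence of at most $3\omega^2/n$ times the expected number of queries in column $j$. Averaged over $j$ and $w$, this is at most $3\omega^2Q/n^2$. By the inequalities of Pinsker and Jensen, the expected fraction of wrong signs is at least $\frac12\{1-(3\omega^2Q/(2n^2))^{1/2}\}$. Therefore $Q\ge0.06\,n^2/\omega^2$, which proves the theorem. \qed

\subsection{Proof of Theorem~\ref{th:entry}}

Fix an integer $k\ge22$ with $42/k\le\nu$, and put $R\define4k+2$. In this proof $C$ denotes constants which may depend on $k$, and limits are taken as $n\to\infty$. ``With high probability'' means with probability tending to one, uniformly over the algorithms considered.

\textbf{(I) The hidden chain.} Take layers $0,\dots,R$ of $n$ vertices each, and a sign $s$. Attach independent hidden variables to the vertices as follows.
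\begin{itemize}
\item Each vertex $i$ of an odd layer carries a standard normal variable $x_i$.
\item Each vertex $t$ of an \emph{inner} even layer $2,4,\dots,R-2$ carries a uniform sign $\sigma_t$.
\item On layer $0$ we set $\sigma_t=1$, and on layer $R$ we set $\sigma_t=s$.
\end{itemize}
Let $\theta\define1/100$ and $\eta\define\theta/\sqrt n$. For vertices $t$ and $i$ in adjacent layers, with $t$ in the even one, put
\[
M(t,i)=M(i,t)\define\eta\,\sigma_tx_i+g_{ti},
\]
where the $g_{ti}$ are independent standard normal variables. All other entries of $M$ are zero.

\begin{lemma}\label{lem:hidden}
For every adaptive algorithm that queries at most $n^{2-21/k}$ entries of $M$, the total variation distance between the laws of the transcript under $s=1$ and $s=-1$ tends to zero, uniformly in the algorithm.
\end{lemma}

We first deduce the theorem, and then prove the lemma in steps (III)--(V).

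\textbf{(II) Reduction to Lemma~\ref{lem:hidden}.} Add a vertex $o$ joined to all of layer $0$ and a vertex $o'$ joined to all of layer $R$. Let $\hat A$ be the symmetric matrix with entries $n^{-1/2}$ on these new edges and $n^{-1/2}\operatorname{sign}M(t,i)$ between adjacent layers. The distance from $o$ to $o'$ is $r\define R+2$, and $\|\hat A\|_\Fr^2\le2rn$.

Let $\psi_l$ be the vector on layer $l$ with coordinates $\sigma_t/\sqrt n$ if $l$ is even, and $\operatorname{erf}(\eta x_i/\sqrt2)$ if $l$ is odd. Then $\|\psi_l\|^2=1$ for even $l$, and $\|\psi_l\|^2\to2\theta^2/\pi$ in probability for odd $l$. Given the hidden variables, the block $\hat A_l$ mapping layer $l-1$ to layer $l$ has independent entries bounded by $n^{-1/2}$, and its mean is $\psi_l\psi_{l-1}^\top$. The standard bound for matrices with independent bounded entries \citep[Theorem~4.4.5]{vershynin} gives $\|\hat A\|\le C_0$ with high probability, for an absolute constant $C_0$.

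Put $w_0\define\psi_0$ and $w_l\define\hat A_lw_{l-1}$. Given the hidden variables and the preceding blocks, $\langle\psi_l,w_l\rangle$ has mean $\|\psi_l\|^2\langle\psi_{l-1},w_{l-1}\rangle$ and variance at most $\|\psi_l\|^2\|w_{l-1}\|^2/n$. Applying Chebyshev's inequality $R$ times, we obtain
\[
s\,\hat A^r(o',o)=\langle\psi_R,w_R\rangle\longrightarrow c_*\define(2\theta^2/\pi)^{2k+1}\quad\text{in probability.}
\]

Fix $\lambda>0$ so small that $C_0\lambda\le1/2$ and $2rC_0^{r+2}\lambda^2\le c_*/4$. Let $m$ be the largest odd integer not exceeding $d/r$, and set
\[
p\define S_m^r,\qquad A\define\frac\lambda m\hat A,\qquad n\define\Big\lfloor\frac{\Phi^2m^2}{2r\lambda^2}\Big\rfloor .
\]
Then $\|A\|_\Fr\le\Phi$. With high probability, $\|A\|\le1/2$ and, by \eqref{eq:taylor}, $s\,p(A)(o',o)\ge\lambda^rc_*/2$. An estimate within $\eps_\nu\define\lambda^rc_*/4$ therefore determines $s$.

Each oracle call can be simulated with at most one query to $M$. By Lemma~\ref{lem:hidden}, success with probability $2/3$ requires more than $n^{2-21/k}$ calls once $d$, and hence $n$, is large. Since $n\ge(d\Phi)^2/C$, the theorem follows.

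\textbf{(III) The revealed matrix.} We may assume that the algorithm is deterministic and never repeats a query. Put $\delta\define n^{-2/k}$, so that there are at most $\delta^{21/2}n^2$ queries. Call a vertex \emph{heavy} if it is an endpoint of at least $\delta^5n$ queries, and \emph{light} otherwise. For large $n$ there are at most $\delta^5n$ heavy vertices.

When the algorithm stops, we reveal in addition all entries at heavy vertices. This can only increase the total variation distance. At most $3\delta^5n^2$ pairs are revealed in all.

Let $G\define\eta M$, and let $J$ be $G$ with the unrevealed entries set to zero. Write $\Pi_l$, $P$ and $P_{\mathsf S}$ for the coordinate projections onto layer $l$, the heavy vertices and a set $\mathsf S$, respectively. Put $P_l\define P\Pi_l$, and let $\one_l$ be the indicator vector of layer $l$. Then
\begin{equation}\label{eq:J}
J=J^\circ+PG+(I-P)GP,
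\end{equation}
where $J^\circ$ consists of the queried entries with two light endpoints. We claim that, for either value of $s$, the following hold with high probability.
\begin{itemize}
\item[(a)] $\|G\|\le7\theta$, and all entries of $x$, $M$, $G\one_0$ and $G\one_R$ are at most $\log n$ in modulus.
\item[(b)] $\|P_{\mathsf S}GP_{\mathsf S}\|\le\delta$ and $\|P_{\mathsf S}\Pi_lG^2\Pi_{l+2}P_{\mathsf S}\|\le\delta$ for all $l$ and all $\mathsf S$ with $|\mathsf S|\le\delta^3n$.
\item[(c)] $\|J^\circ\|\le\delta^{5/2}\log n$.
\end{itemize}

For (a), each block $G_l\define\Pi_lG\Pi_{l+1}$ is the sum of a Gaussian part and a mean part, whose norms are at most $3\theta$ and $2\theta^2$ with high probability. Moreover $\|G\|\le2\max_l\|G_l\|$. The entrywise bounds follow from Gaussian tails and a union bound.

For (b), it suffices to show that $\|P_{\mathsf S}ZG_lP_{\mathsf S}\|=O(\delta^{3/2}\log n)$ for $Z=\Pi_l$ and for $Z=G_{l-1}$. Condition on the hidden variables and on $Z$, assuming $\|Z\|\le1$ and $\max_i|x_i|\le\log n$. The mean part of $G_lP_{\mathsf S}$ has Frobenius norm at most $\eta^2(n|\mathsf S|)^{1/2}\log n\le\delta^{3/2}\log n$. For fixed unit vectors, the bilinear form of the Gaussian part of $ZG_l$ is centred normal with standard deviation at most $\eta$. Take $1/4$-nets of the unit spheres of all coordinate subspaces of dimension $\lfloor\delta^3n\rfloor$ in the two relevant layers. There are at most $(9n)^{2\delta^3n}$ pairs of net points. A union bound shows that, with high probability, the Gaussian part contributes at most $C\eta(\delta^3n\log n)^{1/2}$ simultaneously for all $\mathsf S$.

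For (c), call a query \emph{early} if each of its endpoints has occurred in fewer than $\delta^5n$ previous queries. Every vertex belongs to at most $2\delta^5n$ early queries. The matrix $J^\circ$ is obtained from the matrix of early entries of $G$ by setting the heavy rows and columns to zero, so it suffices to bound the latter. Its mean part has norm at most $2\delta^5n\eta^2\log n$.

Given the hidden variables, its Gaussian part is a sum $\sum_jg_jB_j$ over the successive queries. Here $g_j$ is standard normal and independent of the past, $B_j$ is symmetric and predictable, and $\sum_jB_j^2\preceq vI$ with $v=2\delta^5n\eta^2$. For such a sum of $n'\times n'$ matrices, \citet[Theorem~2.3]{tropp} gives
\[
\Prob\Big(\Big\|\sum_jg_jB_j\Big\|\ge u\Big)\le2n'e^{-u^2/(2v)}.
\]
This proves (c).

From now on we fix a realisation satisfying (a)--(c). Put $f\define J\one_0$ and $f'\define J\one_R$, which are supported on layers $1$ and $R-1$. By \eqref{eq:J}, for large $n$,
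\begin{equation}\label{eq:sizes}
\|J\|\le15\theta,\qquad\|J\|_\Fr^2+\|f\|^2+\|f'\|^2\le C\delta^5n\log^2n .
\end{equation}

\textbf{(IV) The likelihood ratio.} The choice of each query depends only on earlier answers. Hence, given the hidden variables, the likelihood of the transcript is proportional to the product of $\exp\{J(t,i)\sigma_tx_i-\eta^2x_i^2/2\}$ over the revealed pairs. Let $d_i\le2n$ be the number of revealed entries at $i$. Summing over the inner signs and integrating over $x$, we find that the likelihood of $s$ is proportional to $\mathcal Z(1,s)$, where
\begin{gather*}
\mathcal Z(\alpha,\alpha')\define\int e^{-V(x)+\alpha\langle f,x\rangle+\alpha'\langle f',x\rangle}\,dx,\\
V(x)\define\frac12\sum_i(1+\eta^2d_i)x_i^2-\sum_{t\text{ inner}}\log\cosh(Jx)_t .
\end{gather*}
Here $x$ ranges over the vectors supported on the odd layers. Let $\mu_{\alpha,\alpha'}$ be the corresponding probability measure. Since $V$ is even, $\mathcal Z(-\alpha,-\alpha')=\mathcal Z(\alpha,\alpha')$. Integrating the mixed derivative of $\log\mathcal Z$ therefore gives
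\begin{equation}\label{eq:LR}
2\log\frac{\mathcal Z(1,1)}{\mathcal Z(1,-1)}=\int_{-1}^1\int_{-1}^1\Cov_{\mu_{\alpha,\alpha'}}\big(\langle f,x\rangle,\langle f',x\rangle\big)\,d\alpha\,d\alpha'.
\end{equation}

The Hessian of $V$ is $I+\Xi(x)$, where
\[
\Xi(x)\define\operatorname{diag}(\eta^2d_i)-JD(x)J .
\]
The matrix $D(x)$ is diagonal, with entries $1-\tanh^2(Jx)_t$ on the inner even layers and zero elsewhere. By \eqref{eq:sizes}, $\|\Xi(x)\|\le1/2$ for all $x$.

A measure whose potential has Hessian at least $I/2$ has covariance matrix at most $2I$. Under such a measure, a $1$-Lipschitz function exceeds its mean by $u$ with probability at most $e^{-u^2/4}$ \citep[see][Chapters~4 and~5]{bgl}. The mean of $\mu_{0,0}$ is zero. Differentiating in $\alpha$ and $\alpha'$ shows that the mean of $\mu_{\alpha,\alpha'}$ has norm at most $2(\|f\|+\|f'\|)$. Thus $\int\|Jx\|^2d\mu_{\alpha,\alpha'}\le C\delta^5n\log^2n$ by \eqref{eq:sizes}.

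Call $x$ \emph{good} if $\|Jx\|^2\le\delta^4n/2$. It follows that, for large $n$ and all $\alpha,\alpha'\in[-1,1]$,
\begin{equation}\label{eq:bad}
\mu_{\alpha,\alpha'}(x\text{ is not good})\le\chi\define e^{-\delta^4n/16}.
\end{equation}

We now describe $\Xi(x)$ for good $x$. For $1\le l\le R-1$, define maps on the vectors supported on the odd layers by
\[
F_l\define P_l\quad(l\text{ odd}),\qquad F_l\define10P_lG\quad(l\text{ even}).
\]
Then $\|F_l\|\le1$, and $F_l$ depends only on the layers within distance one of $l$. By (b),
\begin{equation}\label{eq:orth}
\|F_lF_{l'}^\top\|\le C\delta\quad\text{for }l\ne l',
\end{equation}
and this product vanishes if $|l-l'|>2$. We claim that, for good $x$,
\begin{equation}\label{eq:structure}
\Xi(x)=\sum_lF_l^\top H_l(x)F_l+E(x),\qquad\|H_l(x)\|\le\tfrac12,\qquad\|E(x)\|\le C\delta,
\end{equation}
where $E(x)$ couples only layers at distance at most two.

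To see this, write $\approx$ for equality up to $C\delta$ in norm, all matrices being restricted to the odd layers. By \eqref{eq:J}, (b) and (c), we may replace $J$ by $GP+PG$ in $JDJ$. Since $D$ commutes with $P$ and $\|PGP\|\le\delta$, the cross terms are negligible, and
\[
JDJ\approx GPDPG+PGDGP .
\]
The first term equals $\sum_{l\text{ even}}F_l^\top(D/100)F_l$. The second consists of the blocks $P_lGDGP_l$, $l$ odd, which have the required form, and of the blocks $P_lGDGP_{l+2}$ and their transposes.

On layer $l+1$, write $D=I-D'-D''$. Here $D'$ contains the entries $\tanh^2(Jx)_t$ that are at most $\delta$, and $D''$ contains the others. Since $x$ is good, $D''$ is supported on at most $\delta^3n/2$ vertices. The contribution of $I$ to $P_lGDGP_{l+2}$ is at most $\delta$ by the second part of (b). That of $D'$ is at most $\delta$. That of $D''$ is at most $\delta$ by the first part of (b), applied to the union of its support and the heavy vertices.

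Finally, $d_i\le2\delta^5n$ for light $i$, so that $\operatorname{diag}(\eta^2d_i)\approx\sum_{l\text{ odd}}P_l\operatorname{diag}(\eta^2d_i)P_l$. This proves \eqref{eq:structure}. The statement about the range of $E$ holds because every other term in \eqref{eq:structure} has this range.

\textbf{(V) Decay of the covariance.} Fix $\alpha,\alpha'\in[-1,1]$. Let $(X_\tau)_{\tau\ge0}$ be the stationary Langevin diffusion with invariant law $\mu=\mu_{\alpha,\alpha'}$ and generator $\Delta+\langle\nabla\log\mu,\nabla\rangle$, and let $(\mathcal P_\tau)$ be its semigroup. The derivative of its flow in the direction $f$ solves
\[
Y'(\tau)=-\{I+\Xi(X_\tau)\}Y(\tau),\qquad Y(0)=f .
\]
In particular, $\|Y(\tau)\|\le e^{-\tau/2}\|f\|$. The identity $\Cov_\mu(\phi,\phi')=\int_0^\infty\mu\langle\nabla\phi,\nabla\mathcal P_\tau\phi'\rangle\,d\tau$ gives the Helffer--Sj\"ostrand representation
\begin{equation}\label{eq:HS}
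\Cov_\mu\big(\langle f,x\rangle,\langle f',x\rangle\big)=\int_0^\infty\E\langle f',Y(\tau)\rangle\,d\tau .
\end{equation}

Define the finite quantities
\[
m_l\define\int_0^\infty\E\|F_lY(\tau)\|\,d\tau,\qquad B_l\define\max_{l'\ge l}\int_0^\infty\E\|\Pi_{l'}Y(\tau)\|\,d\tau .
\]
By Duhamel's formula, $Y(\tau)=e^{-\tau}f-\int_0^\tau e^{-(\tau-u)}\Xi(X_u)Y(u)\,du$. Hence every fixed linear map $T$ with $Tf=0$ and $\|T\|\le1$ satisfies
\begin{equation}\label{eq:duhamel}
\int_0^\infty\E\|TY(\tau)\|\,d\tau\le\int_0^\infty\E\big[\|T\Xi(X_\tau)Y(\tau)\|;\,X_\tau\text{ good}\big]\,d\tau+\chi\|f\| .
\end{equation}
Here the times at which $X_\tau$ is not good are handled by stationarity, \eqref{eq:bad} and the deterministic bound on $\|Y(\tau)\|$.

Take $T=F_l$ with $l\ge4$ in \eqref{eq:duhamel}, and insert \eqref{eq:structure}. The $l$th term of the sum contributes at most $m_l/2$. The other terms and $E$ involve only layers from $l-3$ onwards, and have norm at most $C\delta$ by \eqref{eq:orth} and \eqref{eq:structure}. Therefore
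\[
m_l\le C\delta B_{l-3}+2\chi\|f\|,\qquad l\ge4 .
\]
Next take $T=\Pi_l$ with $l\ge5$. Only the terms $l-1$, $l$ and $l+1$ of the sum contribute. With the convention $m_R=0$, we obtain
\[
\int_0^\infty\E\|\Pi_lY(\tau)\|\,d\tau\le m_{l-1}+m_l+m_{l+1}+C\delta B_{l-2}+\chi\|f\| .
\]
Since $B_l$ is non-increasing in $l$, the two bounds combine to give
\[
B_l\le C\delta B_{l-4}+C\chi\|f\|,\qquad l\ge5 .
\]
We have $B_1\le2\|f\|$ and $R-1=4k+1$, so $k$ iterations yield $B_{R-1}\le C(\delta^k+\chi)\|f\|$.

Recall that $f'$ is supported on layer $R-1$, that $\|f\|\|f'\|\le n$ by \eqref{eq:sizes}, and that $\delta^k=n^{-2}$. The covariance in \eqref{eq:HS} is thus at most $Cn(n^{-2}+\chi)=O(1/n)$ in modulus, uniformly in $\alpha$ and $\alpha'$. By \eqref{eq:LR}, the log-likelihood ratio of the transcript is $O(1/n)$ on an event of high probability under either value of $s$. The total variation distance therefore tends to zero. This proves Lemma~\ref{lem:hidden}, and with it the theorem. \qed

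\end{document}
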